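\documentclass[10pt]{amsart}
\usepackage{algorithm,algorithmic,amsmath,amssymb,hyperref}

\title[Turing model complexity of geodesically convex optimization]{On the Turing model complexity of geodesically convex optimization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cP}{\mathcal{P}}

\newtheorem{defin}{Definition}[section]
\newtheorem{definition}[defin]{Definition}
\newtheorem{theorem}[defin]{Theorem}
\newtheorem{corollary}[defin]{Corollary}
\newtheorem{lemma}[defin]{Lemma}

\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\Log}{Log}

\begin{document}

\begin{abstract}
A convex function on Euclidean space can be minimized in time polynomial in the dimension and in the number of digits of accuracy. We prove the corresponding statement for geodesically convex functions of positive definite matrices. The algorithm is randomized, uses function values only, and extends to real analytic Hadamard manifolds. It finds cutting planes by shooting random geodesic rays, and it keeps the bit sizes small by Diophantine approximation in every iteration.
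\end{abstract}

\maketitle

\section{Introduction}

Many non-convex problems over the cone $\cP^n$ of positive definite matrices become convex when line segments are replaced by geodesics of the Hessian metric of $-\ln\det X$. Examples are operator scaling \cite{AGLOW}, norm minimization over group orbits \cite{BFGOWW}, and the computation of means, medians and enclosing balls of matrices \cite{Bhatia,HNW}. In Euclidean space, convexity alone guarantees tractability: by a theorem of Gr\"otschel, Lov\'asz and Schrijver \cite{GLS}, the ellipsoid method minimizes any convex function that one can evaluate, in time polynomial in $\log(1/\epsilon)$. For geodesic convexity such running times have so far been obtained one class of functions at a time.

The obstacle is that a subgradient at $Y$ confines the minimizer to a half-space in the normal coordinates at $Y$. These half-spaces are in general not convex, and there is no chart in which all of them are flat. Whether the ellipsoid method nevertheless has a geodesic counterpart is a question that arose in the work on scaling problems \cite{AGLOW,BFGOWW}. It was posed formally by Criscitiello, Mart\'inez-Rubio and Boumal \cite{CMB}, who also gave an algorithm for spaces of constant curvature. To our knowledge the case of $\cP^n$ has remained open.

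Our main result reads as follows. Write $\cB(R)$ for the closed geodesic ball of radius $R$ around the identity matrix. An \emph{evaluation oracle} for $f$ takes a rational point $X$ and an integer $j$, and returns an integer multiple of $2^{-j}$ within $2^{-j}$ of $f(X)$.

\begin{theorem}
\label{th:main}
Let $R,L$ be positive integers, and let $\epsilon,\beta$ be negative powers of two. Let $f\colon\cB(R+1)\to[-L,L]$ be geodesically convex and $L$-Lipschitz, and put
\[
\val=\min\{f(X) : X\in\cB(R)\}.
\]
Given an evaluation oracle for $f$, a randomized Turing machine can find a rational matrix $X^*\in\cB(R)$ such that
\[
f(X^*)-\val\le\epsilon
\]
with probability at least $1-\beta$. Its running time is polynomial in $n$, $R$, $\log_2L$, $\log_2(1/\epsilon)$ and $\log_2(1/\beta)$.
\end{theorem}

No smoothness or strong convexity is assumed. One cannot replace $R$ by $\log R$, since the output may need $\Omega(R)$ bits. The number of queries also has to grow almost linearly with $R$ in negative curvature \cite{CB,HM}.

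Our rounding steps follow the analysis of the short-step interior point method by de Klerk and Vallentin \cite{dKV}. They prove an a priori bound on the local norm in terms of the Euclidean one, and conclude that each iterate may be replaced by a Diophantine approximation of small bit size. We use this scheme for our iterates and for our ellipsoids. To find cutting planes, we work to $O(m)$ digits and truncate geodesics to polynomials of degree $m$. Markov's inequality then limits how fast a geodesic inside a convex set can move, in the norm defined by that set, however thin the set is. From this we deduce that a random geodesic ray rarely leaves the set at a grazing angle. At the exit point of such a ray, the curved half-space may be replaced by a flat one.

The question in \cite{CMB} asks for more than polynomial time, namely for a deterministic method with a number of queries linear in $\log(1/\epsilon)$, on general manifolds. We do not obtain these refinements. Our algorithm is randomized, its running time has a large degree, and it needs an analytic metric (Corollary~\ref{cor:hadamard}).

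We end with the closest earlier results. The Riemannian subgradient method \cite{ZS} applies to all our functions, but takes a number of steps polynomial in $1/\epsilon$; see \cite{DSW} for recent first-order methods. Rusciano \cite{Rusciano} showed that a number of queries logarithmic in $1/\epsilon$ suffices, by querying centerpoints for which no efficient algorithm is known. The second-order methods of \cite{AGLOW,BFGOWW} and the interior point methods of Hirai, Nieuwboer and Walter \cite{HNW} are polynomial in $R$ and $\log(1/\epsilon)$, but need a bound on third derivatives or a self-concordant barrier. Lee and Valiant \cite{LV} gave a randomized ellipsoid method for functions that are star-convex about their minimizer. In our setting this property holds in normal coordinates at the minimizer, which are unknown.

\section{Preliminaries}

Constants implied by $O(\cdot)$ are absolute. We write $\|\cdot\|$ for the Euclidean norm and its operator norm, and $\B(\rho)$ for the closed ball of radius $\rho$ around $0\in\R^d$.

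\subsection{The geometry of the cone}

The following facts are standard; see \cite[Chapter 6]{Bhatia} and \cite[Chapter 3]{Udriste}.
\begin{itemize}
\item The local norm of a symmetric matrix $V$ at $X\in\cP^n$ and the geodesic distance are
\[
\|V\|_X=\|X^{-1/2}VX^{-1/2}\|_F,\qquad \dist(X,Y)=\|\log(X^{-1/2}YX^{-1/2})\|_F .
\]
In particular,
\begin{equation}
\label{eq:dikin}
\dist(X,X+V)\le2\|V\|_X\quad\text{if }\|V\|_X\le\tfrac12 .
\end{equation}
Congruences $X\mapsto GXG^{\sf T}$ with $G$ invertible are isometries.
\item The geodesic through $X$ with velocity $V$ is $s\mapsto X\exp(sX^{-1}V)$. It reaches $Y$ at time $1$ exactly if $V=\log_XY:=X\log(X^{-1}Y)$.
\item A function is \emph{geodesically convex} if it is convex along geodesics. The functions $\dist(X,\cdot)$ are examples. On a Hadamard manifold, such as $\cP^n$ or $\cP^n\times\R$, a geodesically convex $f$ has a subgradient at each interior point $X$ of its domain. This is a linear form $g$ with $f(Y)\ge f(X)+g(\log_XY)$ for all $Y$.
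\end{itemize}

\subsection{Computing with real and rational numbers}

We call a real vector \emph{available} if we can approximate it within $2^{-j}$, for any $j$, in time polynomial in $j$ and the parameters of the problem. A uniformly random point of a rational cube is available, since its digits may be generated on demand. We also use that square roots, logarithms and powers with exponent in $[-1,1]$ of a matrix in $\cB(R+1)$ can be approximated in time polynomial in $n$, $R$ and the number of digits.

The continued fraction method gives the following rounding procedure.

\begin{theorem}[cf.\ Corollary 2.2 in \cite{dKV}]
\label{th:round}
Given an available $x\in\R^k$ and a rational $0<\nu<1/2$, one can compute in polynomial time a rational vector within distance $\nu$ of $x$, of bit size $O(k\log(k(1+\|x\|)/\nu))$.
\end{theorem}

\subsection{Analytic charts}

Most of the proof uses only the following properties of geodesics in local coordinates.

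\begin{definition}
\label{def:chart}
Let $D=\{z\in\mathbb{C}^d:\|z\|<50\}$. An \emph{analytic chart} is a pair of holomorphic maps $\Exp,\Log\colon D\times D\to\mathbb{C}^d$, real at real arguments, with
\[
\|\Exp(y,v)-(y+v)\|\le1,\qquad \|\Log(y,z)-(z-y)\|\le1,
\]
such that the following hold for all real arguments for which they are defined:
\begin{enumerate}
\item $\Log(y,\Exp(y,v))=v$ and $\Exp(y,\Log(y,z))=z$;
\item each \emph{geodesic} $\gamma(s)=\Exp(y,sv)$ satisfies $\gamma(0)=y$, $\gamma'(0)=v$ and
\begin{equation}
\label{eq:geodesic}
\Log(\gamma(r),\gamma(s))=(s-r)\gamma'(r).
\end{equation}
\end{enumerate}
The chart is \emph{computable} if both maps can be evaluated to $j$ digits in time polynomial in $d$ and $j$.
\end{definition}

For arguments of norm at most $40$, Cauchy's estimates show that the first and second derivatives of both maps have norm $O(1)$, and that $\|D_v\Exp-I\|\le1/10$. In particular, first derivatives may be computed by finite differences, and
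\begin{equation}
\label{eq:taylor}
\Exp(y,v)=y+v+O(\|v\|^2),\qquad \Log(y,z)=z-y+O(\|z-y\|^2).
\end{equation}

We identify a symmetric matrix $x$ with the vector of its entries on and above the diagonal, so that $\|x\|\le\|x\|_F\le\sqrt2\|x\|$.

\begin{lemma}
\label{lem:chart}
Let $\delta=10^{-5}$ and $X\in\cP^n$. In the coordinates
\[
(x,t)\mapsto(Y(x),t),\qquad Y(x)=X^{1/2}(I+\delta x)X^{1/2},
\]
the exponential and logarithm maps of $\cP^n\times\R$ extend to a computable analytic chart of dimension $d=\binom{n+1}{2}+1$.
\end{lemma}

\begin{proof}
By congruence we may take $X=I$. On the last coordinate the two maps are addition and subtraction. On the others, with $Y=I+\delta y$, they are
\begin{align*}
\Exp(y,v)&=\delta^{-1}(Y\exp(W)-I), & W&=\delta Y^{-1}v,\\
\Log(y,z)&=\delta^{-1}Y\log(I+W), & W&=\delta Y^{-1}(z-y).
\end{align*}
For complex symmetric arguments in $D$ we have $\|Y^{\pm1}\|\le1.001$ and $\|W\|_F\le143\delta$. Both power series therefore converge geometrically. Their terms of degree at least two contribute at most $1.001\cdot143^2\delta<1$. Properties (1) and (2) hold because geodesics between two points are unique.
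\end{proof}

We need one fact on analytic functions. It rests on A.~A.~Markov's inequality: a real polynomial $P$ of degree at most $m$ satisfies $\max_{[0,1]}|P'|\le2m^2\max_{[0,1]}|P|$.

\begin{lemma}
\label{lem:markov}
Let $h$ be holomorphic on $\{|s|<3\}$, real on the real axis, and bounded by $H$. Let $m\ge1$ be an integer and put
\[
M=2^{-m}H+\max\{|h(j/(2m^2))| : j=0,\dots,2m^2\}.
\]
Then $|h'|\le6m^2M$ and $|h''|\le16m^4M$ on $[0,1]$.
\end{lemma}

\begin{proof}
Let $P$ be the Taylor polynomial of degree $m$ at $0$. Then $|h-P|\le2^{-m}H$ for $|s|\le3/2$. Hence $|h'-P'|\le2M$ and $|h''-P''|\le8M$ on $[0,1]$. Every point of $[0,1]$ is within $1/(4m^2)$ of a node $j/(2m^2)$, so Markov's inequality gives $\max|P|\le M+\frac12\max|P|$. Thus $|P|\le2M$, $|P'|\le4m^2M$ and $|P''|\le8m^4M$ on $[0,1]$.
\end{proof}

\section{The random ray, ellipsoid algorithm}
\label{sec:local}

Fix a computable analytic chart of dimension $d\ge2$ and an integer $m$ with $2^m\ge12d$, and put $\alpha=2^{-m}$. Let $F\colon\B(10)\to\R$ be a $2$-Lipschitz function, given by an evaluation oracle, with two properties:
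\begin{enumerate}
\item[(F1)] for each $y\in\B(10)$ there is a $g$ with $F(z)\ge F(y)+\langle g,\Log(y,z)\rangle$ for all $z\in\B(10)$;
\item[(F2)] $F(0)\le-\alpha$, and $C=\{y:F(y)\le0\}$ is contained in $\B(1)$.
\end{enumerate}
By (F1) and \eqref{eq:geodesic}, $F$ is convex along geodesics. So $C$ contains the geodesic segment between any two of its points. We work with the compact set
\[
S=\{\Log(0,y):y\in C\}.
\]
It is star-shaped about $0$, but need not be convex. Since $\|\Exp(0,v)\|\le1.1\|v\|$ on $\B(40)$, we have
\begin{equation}
\label{eq:sandwich}
\B(\alpha/3)\subseteq S\subseteq\B(2).
\end{equation}
The \emph{exit time} of a vector $w$ is $r(w)=\max\{s\in[0,1]:sw\in S\}$. If $r(w)<1$, then $F$ vanishes at $\Exp(0,r(w)w)$.

The task is to find a point of $S$ whose last coordinate is, in absolute value, within a polynomial factor of the largest possible. Algorithm~\ref{alg:ray} does this by maintaining an ellipsoid $E=c+A\,\B(1)$. Its parameters are
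\begin{gather*}
N=48d^2m,\qquad \Lambda=K_1d^7m^6,\qquad \kappa=K_2m^4\Lambda,\qquad \Phi=64d^4N\kappa,\\
\sigma=2^{-K_3m},\qquad \nu=\sigma^2,\qquad \tau=\frac1{8d},\qquad \mu=1+\frac1{16d^2},\qquad \lambda=\frac1{64d^2}.
\end{gather*}
Here $K_1,K_2,K_3$ are sufficiently large absolute integer constants, chosen in this order. The numbers $d$, $N$, $\kappa$ and $1/\alpha$ are all $2^{O(m)}$. We may therefore assume that $1/\sigma$ exceeds each of the fixed polynomials in them that occur below.

\begin{algorithm}
\caption{Random ray algorithm with Diophantine approximation}
\label{alg:ray}
\begin{algorithmic}
\STATE $c\leftarrow0$, $A\leftarrow2I$
\FOR{$k=1,\dots,N$}
\STATE Draw $\zeta$ uniformly from $[-\frac1{4d^2},\frac1{4d^2}]^d$ and set $w=c+A\zeta$
\STATE Compute $\tilde r$ with $|\tilde r-r(w)|\le1/\kappa$; if $\tilde r\ge2/\kappa$, return $u=w/\kappa$
\STATE Compute $g$ as in Lemma~\ref{lem:subgradient} at the point $y=\Exp(0,r(w)w)$
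\STATE Compute a rational $\tilde\psi$ within $\nu$ of $\psi=\nabla\varphi(0)$, where $\varphi(z)=\langle g,\Log(y,z)\rangle$
\STATE If $A^{\sf T}\tilde\psi=0$, report failure; otherwise set $q=A^{\sf T}\tilde\psi/\|A^{\sf T}\tilde\psi\|$
\STATE Set $c^+=c-\tau Aq$ and $A^+=A\big(\mu(I-qq^{\sf T})+(1-\tau)qq^{\sf T}\big)$
\STATE Replace $(c,A)$ by a rounding of $(c^+,(1+\lambda)A^+)$ with error at most $\nu$, using Theorem~\ref{th:round}
\ENDFOR
\STATE Report failure
\end{algorithmic}
\end{algorithm}

\begin{theorem}
\label{th:local}
Algorithm~\ref{alg:ray} runs in time polynomial in $d$ and $m$. Any vector $u$ that it returns is available and lies in $S$. With probability at least $1/2$ it returns a vector with
\[
|u_d|\ge\frac1\Phi\max_{v\in S}|v_d|.
\]
\end{theorem}

The proof is completed in Section~\ref{sec:ellipsoid}. First we explain the two steps that call the oracle.

\begin{lemma}
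\label{lem:exit}
If $w$ is available and $\|w\|\le2^{O(m)}$, then $r(w)$ is available.
\end{lemma}

\begin{proof}
Write $r=r(w)$ and $\gamma(s)=\Exp(0,sw)$. For bisection it suffices, given $s\in[0,1]$ and $\xi>0$, to certify either $s\ge r-\xi$ or $s\le r+\xi$. We first certify $\|sw\|>2$ or $\|sw\|<3$. In the former case $s>r$. In the latter, convexity of $F\circ\gamma$ and $F(0)\le-\alpha$ give
\[
F(\gamma(s))<-\alpha\xi\ \text{ if } s<r-\xi,\qquad F(\gamma(s))>\alpha\xi\ \text{ if } s>r+\xi .
\]
So it is enough to evaluate $F(\gamma(s))$ within $\alpha\xi/2$.
\end{proof}

Subgradients are obtained from finite differences at a random point, following Lee, Sidford and Vempala \cite{LSV}.

\begin{lemma}
\label{lem:subgradient}
For an available $y\in\B(1)$ one can compute in polynomial time a rational $g$ such that, with probability at least $1-\nu$,
\begin{equation}
\label{eq:subgradient}
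\|g\|\le3\quad\text{and}\quad\langle g,\Log(y,z)\rangle\le F(z)-F(y)+\nu\quad\text{for all }z\in\B(1).
\end{equation}
\end{lemma}

\begin{proof}
Draw $y'$ uniformly from $y+[-\nu^2,\nu^2]^d$. Put $h=\nu^6$ and
\[
D_j^\pm=\pm\big(F(y'\pm he_j)-F(y')\big)/h .
\]
Let $g'$ satisfy (F1) at $y'$. By \eqref{eq:taylor} we have $\|g'\|\le2$ and $D_j^--O(h)\le g_j'\le D_j^++O(h)$. Hence
\[
|D_j^+-g_j'|\le D_j^+-D_j^-+O(h).
\]
As a function of $y'$, the quotient $D_j^-$ is the translate of $D_j^+$ by $he_j$, and both are bounded by $2$. So the right-hand side has mean $O(h/\nu^2)=O(\nu^4)$. It follows that $\|D^+-g'\|\le\nu^2$, except with probability $O(d\nu^2)\le\nu$. Take $g$ within $\nu^2$ of $D^+$. Replacing $(y',g')$ by $(y,g)$ in (F1) then causes an error $O(d\nu^2)\le\nu$.
\end{proof}

\section{An upper bound on the probability of a grazing ray}

For the analysis, fix $b_1,\dots,b_d\in S$ that maximize $|\det(b_1,\dots,b_d)|$. By Cramer's rule, each $v\in S$ is a linear combination of the $b_i$ with coefficients in $[-1,1]$. Put $b_0=0$. The algorithm does not know these points, but we will show that its ellipsoids are likely to contain them. This gives the a priori bound that controls all rounding errors.

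\begin{lemma}
\label{lem:apriori}
If $c+A\,\B(1)$ contains $b_0,\dots,b_d$, then
\[
\|A^{-1}v\|\le2d\quad\text{for all }v\in S,\qquad\text{and}\qquad\|A^{-1}\|\le6d/\alpha .
\]
\end{lemma}

\begin{proof}
The $b_i$ are affinely independent, so $A$ is invertible, and $\|A^{-1}(b_i-b_0)\|\le2$. This gives the first bound. The second follows from \eqref{eq:sandwich}.
\end{proof}

In the rest of this section we consider one iteration, and we assume that
\begin{equation}
\label{eq:invariant}
b_0,\dots,b_d\in c+A\,\B(1)\qquad\text{and}\qquad\|A\|\le2^{9m}.
\end{equation}
Then $\|w\|\le2\|A\|\le2^{10m}$, and so $r(w)\ge2^{-12m}$ by \eqref{eq:sandwich}.

Put $\eta=\sigma/\Lambda$. For $p\in C$ define
\[
\Theta_p(v,s)=\Log\big(0,\Exp(z,s\Log(z,p))\big),\quad\text{where } z=\Exp(0,v),
\]
and let $T_p(v)=\Theta_p(v,\eta)$. Thus $T_p$ moves each point a fraction $\eta$ of the way to $p$. Convexity of $C$ implies $\Theta_p(v,s)\in S$ for $v\in S$ and $s\in[0,1]$.

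\begin{definition}
The vector $w$ is \emph{grazing} for $p$ if $sw\notin T_p(S)$ for all $s\in[r(w)-\sigma,r(w)]$.
\end{definition}

\begin{lemma}
\label{lem:grazing}
For each fixed $p\in C$, the probability that $w$ is grazing for $p$ is $O(d^4m^3/\Lambda)$.
\end{lemma}

\begin{proof}
By Definition~\ref{def:chart}, $\Theta_p$ is holomorphic and bounded by $28$ for $\|v\|<4$, $|s|<3$. Moreover $\Theta_p(v,0)=v$. Cauchy's estimates give $\|DT_p-I\|=O(\eta)$ on $\B(2)$. Hence $T_p$ is injective on $\B(2)$, with Jacobian determinant at least $1-O(d\eta)$.

Next we bound the displacement of $T_p$ in the norm of the ellipsoid. Let $v\in S$, let $e$ be a unit vector, and put $h(s)=e^{\sf T}A^{-1}\Theta_p(v,s)$. By Lemma~\ref{lem:apriori} we have $|h|\le2d$ on $[0,1]$, and $|h|\le168\,d\,2^m$ for $|s|<3$. Lemma~\ref{lem:markov} yields $|h'|=O(dm^2)$ on $[0,1]$. Therefore
\begin{equation}
\label{eq:displacement}
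\|A^{-1}(T_p(v)-v)\|\le\xi\quad\text{for all }v\in S,\qquad\text{where }\xi=O(dm^2\eta).
\end{equation}

Fix $s\in(0,1]$. The point $sw$ is uniformly distributed in
\[
Q=sc+A\,[-\rho,\rho]^d,\qquad \rho=s/(4d^2).
\]
Let $Q'$ be the concentric box with $\rho-\xi$ in place of $\rho$ (empty if $\xi>\rho$). Then $\vol(Q\setminus Q')\le(d\xi/\rho)\vol Q$. By \eqref{eq:displacement}, $T_p$ maps $S\cap Q'$ into $T_p(S)\cap Q$. Writing $W=S\setminus T_p(S)$, we get
\begin{align*}
\vol(W\cap Q)&\le\vol(S\cap Q)-(1-O(d\eta))\vol(S\cap Q')\\
&\le\vol(Q\setminus Q')+O(d\eta)\vol Q .
\end{align*}
Thus $\Pr[sw\in W]=O(d^4m^2\eta/s)$.

If $w$ is grazing, then $sw\in W$ for all $s$ in an interval of length $\sigma$ contained in $[2^{-13m},1]$. By Fubini's theorem,
\[
\sigma\Pr[w\text{ is grazing for }p]\le\int_{2^{-13m}}^1\Pr[sw\in W]\,ds=O(d^4m^3\eta).\qedhere
\]
\end{proof}

We apply this to the points
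\[
p_{ij}=\Exp\Big(0,\frac{j}{2m^2}\,b_i\Big)\in C,\qquad 1\le i\le d,\quad 0\le j\le2m^2,
\]
which do not depend on $w$. There are $O(dm^2)$ of them. So, if $K_1$ is large enough,
\begin{equation}
\label{eq:union}
\Pr[w\text{ is grazing for some }p_{ij}]=O(d^5m^5/\Lambda)\le\frac1{8N}.
\end{equation}
This estimate does not involve $\kappa$. We are therefore free to choose $\kappa$ much larger than $\Lambda$, and this is what makes the flat cut valid.

\begin{lemma}
\label{lem:cut}
Assume that the algorithm does not return a vector in this iteration, that $w$ is grazing for none of the $p_{ij}$, and that $g$ satisfies \eqref{eq:subgradient}. Then
\[
\langle\tilde\psi,b_i\rangle<\langle\tilde\psi,w\rangle\qquad\text{for }i=0,\dots,d .
\]
\end{lemma}

\begin{proof}
Write $r=r(w)$, $\gamma(s)=\Exp(0,sw)$ and $a=\langle\psi,w\rangle$. We have $r\le3/\kappa<1$, so $F(y)=0$ and
\begin{equation}
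\label{eq:phi}
\varphi(z)\le F(z)+\nu\le\nu\qquad\text{for all }z\in C.
\end{equation}
By \eqref{eq:geodesic} the function $\varphi\circ\gamma$ is affine on $[0,r]$. It vanishes at $r$ and has derivative $a$ at $0$. Hence
\begin{equation}
\label{eq:affine}
\varphi(\gamma(s))=(s-r)a .
\end{equation}
Taking $s=0$ and using \eqref{eq:phi} gives $ra\ge\alpha-\nu$. In particular $a\ge\alpha/2$.

We first bound $\varphi$ at a point $p=p_{ij}$. Since $w$ is not grazing for $p$, there are $s\in[r-\sigma,r]$ and $z\in C$ with
\[
\gamma(s)=\Exp(z,\eta\Log(z,p)).
\]
Put $\omega=2^{10m}\sigma\ge\eta$. Both $\gamma(s)$ and $z$ are within $O(\omega)$ of $y$. Thus $\Log(z,p)=\Log(y,p)+O(\omega)$, and \eqref{eq:taylor} gives
\[
\Log(y,z)=\Log(y,\gamma(s))-\eta\Log(y,p)+O(\omega^2).
\]
Take the inner product with $g$. By \eqref{eq:phi} and \eqref{eq:affine},
\[
-\eta\varphi(p)\le\sigma a+\nu+O(\omega^2)\le2\sigma a,
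\]
because $\nu+O(\omega^2)=O(2^{20m}\sigma^2)\le\sigma\alpha/2$. Together with \eqref{eq:phi} this shows that
\[
|\varphi(p_{ij})|\le2\Lambda a\qquad\text{for all }i,j .
\]

Now fix $i\ge1$ and put $h(s)=g^{\sf T}\Log(y,\Exp(0,sb_i))$. This function is holomorphic and $O(1)$ for $|s|<3$, and $h(j/(2m^2))=\varphi(p_{ij})$. Since $2^{-m}\le2a$, Lemma~\ref{lem:markov} gives $|h''|=O(m^4\Lambda a)$ on $[0,1]$. We also know that $h(0)=-ra$, that $h'(0)=\langle\psi,b_i\rangle$, and that $h\le\nu\le a/\kappa$ on $[0,1]$. By Taylor's theorem, for $0<s\le1$,
\[
\langle\psi,b_i\rangle\le\frac{ra+\nu}{s}+O(m^4\Lambda as)\le a\Big(\frac4{\kappa s}+O(m^4\Lambda s)\Big).
\]
For $s=16/\kappa$ the right-hand side is $a(1/4+O(1/K_2))\le a/2$.

Hence $\langle\psi,b_i-w\rangle\le-a/2\le-\alpha/4$, and this is also true for $i=0$. Replacing $\psi$ by $\tilde\psi$ changes the left-hand side by at most $\nu(2+2^{10m})<\alpha/4$.
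\end{proof}

\section{Rounding the current ellipsoid}
\label{sec:ellipsoid}

The update in Algorithm~\ref{alg:ray} is a shallow cut in the sense of Yudin and Nemirovski; see \cite[\S3.3]{GLS}. We verify its effect, including the rounding.

\begin{lemma}
\label{lem:update}
Assume \eqref{eq:invariant} and the conclusion of Lemma~\ref{lem:cut}. Then the rounded pair $(c',A')$ is defined, the ellipsoid $c'+A'\,\B(1)$ contains $b_0,\dots,b_d$, and
\[
|\det A'|\le e^{-1/(32d)}|\det A|,\qquad\|A'\|\le e^{1/(8d^2)}\|A\| .
\]
\end{lemma}

\begin{proof}
We have $\tilde\psi\ne0$, so $q$ is defined. Let $z=A^{-1}(b_i-c)$ and $t=\langle q,z\rangle$. Then $\|z\|\le1$ and $-1\le t\le\langle q,\zeta\rangle\le1/(4d)$. Therefore
\[
\|(A^+)^{-1}(b_i-c^+)\|^2\le\frac{(t+\tau)^2}{(1-\tau)^2}+\frac{1-t^2}{\mu^2}.
\]
The right-hand side is convex in $t$ and equals $1$ at $t=-1$. At $t=1/(4d)$ it is at most
\[
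\frac{4}{25d^2}+\frac{1-1/(16d^2)}{1+1/(8d^2)}\le1,
\]
as $d\ge2$. So $E^+=c^++A^+\B(1)$ contains all the $b_i$. Moreover $|\det A^+|=(1-\tau)\mu^{d-1}|\det A|\le e^{-1/(16d)}|\det A|$ and $\|A^+\|\le\mu\|A\|$.

Lemma~\ref{lem:apriori} now applies to $E^+$. A Euclidean error $\nu$ is therefore an error of at most $6d\nu/\alpha\le\lambda/2$ in the norm of $E^+$:
\[
\|(A^+)^{-1}(c'-c^+)\|\le\lambda/2,\qquad\|(A^+)^{-1}A'-(1+\lambda)I\|\le\lambda/2 .
\]
The singular values of $(A^+)^{-1}A'$ thus lie in $[1+\lambda/2,1+2\lambda]$. The lower bound shows that the new ellipsoid contains $E^+$. The upper bound gives the two estimates.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:local}]
In every run, an iteration increases $\|A\|$ to at most $e^{1/(8d^2)}\|A\|+\nu$, and it moves $c$ by at most $\|A\|+\nu$. So $c$ and $A$ have norm $2^{O(m)}$ throughout. By Theorem~\ref{th:round} their bit size is always $O(d^2m)$. With Lemmas~\ref{lem:exit} and~\ref{lem:subgradient} this bounds the running time. A vector is returned only if $r(w)\ge1/\kappa$, and then it lies in $S$.

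Let $H=\max_{v\in S}|v_d|$, and consider an iteration in which \eqref{eq:invariant} holds. By Lemma~\ref{lem:apriori} the last row of $A$ has norm at least $H/(2d)$. Hence $|A_{dj}|\ge H/(2d^2)$ for some $j$. Conditioning on all coordinates of $\zeta$ except $\zeta_j$, we find
\begin{equation}
\label{eq:small}
\Pr\Big[|w_d|<\frac{H}{64d^4N}\Big]\le\frac1{8N}.
\end{equation}
Call the iteration \emph{bad} if the event in \eqref{eq:union} or in \eqref{eq:small} occurs, or if the computed $g$ violates \eqref{eq:subgradient}. Given the past, this has probability at most $3/(8N)$.

Condition \eqref{eq:invariant} holds initially. By Lemmas~\ref{lem:cut} and~\ref{lem:update} it persists as long as no iteration is bad, since $2e^{N/(8d^2)}=2e^{6m}\le2^{9m}$. So with probability at least $5/8$ no iteration is bad. Suppose that such a run completed all $N$ iterations. Its final matrix would satisfy
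\[
|\det A|\le(2e^{-3m/2})^d<\Big(\frac{\alpha}{6d}\Big)^d,
\]
because $2^m\ge12d$. This contradicts Lemma~\ref{lem:apriori}. The run therefore returns some $u=w/\kappa$, and $|u_d|\ge H/(64d^4N\kappa)=H/\Phi$.
\end{proof}

\section{Improving and rounding the matrix iterate}
\label{sec:outer}

We return to Theorem~\ref{th:main}. Dividing $f$ and $\epsilon$ by $L$, we may assume that $L=1$. Take $d$ and $\delta$ from Lemma~\ref{lem:chart}, and let $m$ be the least integer with
\begin{equation}
\label{eq:m}
2^m\ge12d\qquad\text{and}\qquad\alpha=2^{-m}\le\frac{\delta\epsilon}{64R\Phi}.
\end{equation}
Since $\Phi=O(d^{13}m^{11})$, we have $m=O(\log(nR/\epsilon))$.

Let $X\in\cB(R-\alpha)$ be the current rational iterate. In the chart of Lemma~\ref{lem:chart} at $X$, and with $Y=Y(x)$, define
\begin{equation}
\label{eq:F}
\begin{split}
F(x,t)=\max\{&f(Y)-f(X)-t-\alpha,\ \ t-\alpha,\\
&\dist(I,Y)-R,\ \ \dist(X,Y)-\delta/4\}.
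\end{split}
\end{equation}
On $\B(10)$ we have $\dist(Y(x),Y(x'))\le2\delta\|x-x'\|$ and $\dist(X,Y(x))\ge\delta\|x\|/2$. So $F$ is defined and $2$-Lipschitz there, and it can be evaluated in polynomial time with the oracle for $f$. It is a maximum of geodesically convex functions on $\cP^n\times\R$, which gives (F1). Further, $F(0,0)=-\alpha$, and $F(x,t)\le0$ implies $\|x\|\le1/2$ and $|t|\le\delta/4+\alpha$. This gives (F2).

Run Algorithm~\ref{alg:ray} on $F$. If it returns $u$, write $\Exp(0,u)=(x,u_d)$ and $Y=Y(x)$. Then $Y\in\cB(R)$. We pull $Y$ slightly towards the identity by setting $Z=Y^{1-2\alpha/R}$, so that
\[
Z\in\cB(R-2\alpha),\qquad\dist(Y,Z)\le2\alpha .
\]
The eigenvalues of $Z$ lie in $[e^{-R},e^R]$, and hence $\|V\|_Z\le e^R\|V\|_F$ for all $V$. As in \cite[\S6]{dKV}, this bound tells us how far we may round. Theorem~\ref{th:round} provides a rational symmetric matrix $\bar X$ of bit size $O(n^2(R+m))$ with
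\begin{equation}
\label{eq:roundX}
\|\bar X-Z\|_F\le\alpha e^{-R}/2 .
\end{equation}
By \eqref{eq:dikin} we have $\dist(Z,\bar X)\le\alpha$. Thus $\bar X\in\cB(R-\alpha)$ and $f(\bar X)\le f(Y)+3\alpha$. The bound on the size of $\bar X$ does not depend on the number of earlier iterations.

\begin{lemma}
\label{lem:progress}
If $\Delta=f(X)-\val>\epsilon$, then with probability at least $1/2$ this procedure produces an $\bar X$ with
\[
f(X)-f(\bar X)\ge\frac{\delta\Delta}{16R\Phi}\ge4\alpha .
\]
\end{lemma}

\begin{proof}
Let $X_*$ minimize $f$ on $\cB(R)$, so that $\dist(X,X_*)\le2R$. Consider the point at time $\delta/(8R)$ on the geodesic from $X$ to $X_*$. It lies in $\cB(R)$ and within distance $\delta/4$ of $X$. So it has the form $Y(x)$ with $\|x\|\le1/2$. By convexity its value is at most $f(X)-\delta\Delta/(8R)$. Hence $C$, and therefore $S$, contains a point with last coordinate $-\delta\Delta/(8R)$.

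By Theorem~\ref{th:local} and \eqref{eq:m}, with probability at least $1/2$ we obtain $u\in S$ with $|u_d|\ge\delta\Delta/(8R\Phi)\ge8\alpha$. The second term in \eqref{eq:F} forces $u_d\le\alpha$, so $u_d$ is negative. The first term gives $f(Y)\le f(X)-|u_d|+\alpha$. Consequently $f(X)-f(\bar X)\ge|u_d|-4\alpha\ge|u_d|/2$.
\end{proof}

\section{Summary and conclusion}

Algorithm~\ref{alg:main} collects the steps. We put $J=\lceil(16R\Phi/\delta)\log_2(R/\epsilon)\rceil$.

\begin{algorithm}
\caption{Geodesically convex minimization with Diophantine approximation}
\label{alg:main}
\begin{algorithmic}
\REQUIRE $n,R,\epsilon,\beta$ and an evaluation oracle for $f$, scaled so that $L=1$
\STATE Choose $m$ as in \eqref{eq:m} and set $X\leftarrow I$
\FOR{$k=1,\dots,8J\log_2(1/\beta)$}
\STATE Call Algorithm~\ref{alg:ray} with the function $F$ of \eqref{eq:F}
\IF{it returns a vector}
\STATE Compute the rounded matrix $\bar X$ of \eqref{eq:roundX}
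\STATE Evaluate $f(X)$ and $f(\bar X)$, each within $\alpha$
\STATE If the first estimate exceeds the second by at least $2\alpha$, set $X\leftarrow\bar X$
\ENDIF
\ENDFOR
\STATE Return $X^*=X$
\end{algorithmic}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{th:main}]
All iterates lie in $\cB(R-\alpha)$ and have bit size $O(n^2(R+m))$. So Algorithm~\ref{alg:main} runs in polynomial time. Its test never accepts an increase of $f$, and it always accepts a decrease of at least $4\alpha$.

While the gap $f(X)-\val$ exceeds $\epsilon$, Lemma~\ref{lem:progress} shows that each iteration, with conditional probability at least $1/2$, multiplies it by at most $1-\delta/(16R\Phi)$. The gap never exceeds $R$, so $J$ such successes bring it down to $\epsilon$. From any iterate, the expected number of iterations needed is thus at most $2J$. Each block of $8J$ iterations therefore fails with conditional probability at most $1/4$, and all blocks fail with probability at most $\beta$.
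\end{proof}

Sections~\ref{sec:local}--\ref{sec:ellipsoid} use neither matrices nor the sign of the curvature, and the result extends accordingly. Let $\mathcal M$ be a real analytic Hadamard manifold, and let $\cB(R)$ now denote a ball around a base point. Call $\delta\in(0,1/20]$ \emph{admissible} if the scaled normal coordinates $Y(x)=\exp_X(\delta x)$ have two properties at every $X\in\cB(R)$: the exponential and logarithm maps extend to an analytic chart, and $Y$ is $2\delta$-Lipschitz on $\B(10)$. Scaling by $\delta$ multiplies the Taylor terms of degree $k$ by $\delta^{k-1}$. So, by compactness, all sufficiently small $\delta$ are admissible.

\begin{corollary}
\label{cor:hadamard}
Given an admissible $\delta$, a geodesically convex $L$-Lipschitz function $f\colon\cB(R+1)\to[-L,L]$ on $\mathcal M$ can be minimized over $\cB(R)$ within $\epsilon$, with probability at least $1-\beta$. The number of arithmetic operations, and of evaluations of $f$, of the metric, and of the exponential and logarithm maps, is polynomial in $\dim\mathcal M$, $R/\delta$, $\log_2(L/\epsilon)$ and $\log_2(1/\beta)$.
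\end{corollary}

\begin{proof}
Distance functions on $\mathcal M$ are geodesically convex, so \eqref{eq:F} again satisfies (F1) and (F2). Run Algorithm~\ref{alg:main} with the base point in place of $I$. Take for $\bar X$ the point at time $2\alpha/R$ on the geodesic from $Y$ to the base point. The proofs of Lemma~\ref{lem:progress} and Theorem~\ref{th:main} apply unchanged.
\end{proof}

With a subgradient oracle, the only random choice left in the algorithm is that of the rays. We do not know whether rays that are not grazing can be found deterministically in polynomial time.

\end{document}
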